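\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry,titlesec,amsmath,amssymb,amsthm,enumitem,hyperref}
\titleformat{\subsection}[runin]{\bf}{\thesubsection.}{3pt}{}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\title{\bf Chirality, quasimorphisms, and Hofer growth on the two-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which Hamiltonian diffeomorphisms of the two-sphere move an equator to infinity at linear speed in the Hofer metric. They are exactly those that act on the Jia--Webb graph of equators as hyperbolic isometries whose axis cannot be reversed. They are also exactly those that have linear speed in the fragmentation metric, and those detected by a quasimorphism vanishing on stabilisers of balanced curves. In particular, the property is $C^0$-open and invariant under conjugation by area-preserving homeomorphisms. We also prove that quasimorphisms detect all linear growth in the group itself: an element that is undistorted in the Hofer norm, or in any conjugation-invariant norm, has positive stable commutator length.
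\end{abstract}

\noindent{\it Keywords}: Hofer metric, quasimorphisms, balanced curve graphs, Lagrangian links

\tableofcontents

\section{Introduction}

Equip $S^2$ with the round area form $\omega$ of total area $1$. An \emph{equator} is a smooth simple closed curve bounding two discs of area $\frac12$, and $\alpha$ will always denote the standard one. A conjugation-invariant norm $\nu$ on $\Ham(S^2)$ gives a distance $d_\nu(\beta,\gamma)=\inf\{\nu(g): g\beta=\gamma\}$ between equators. The main examples are the Hofer norm $\|\cdot\|$ and the fragmentation norm $|\cdot|_A$, which is the word norm with respect to maps supported in discs of area at most $A$. The \emph{$\nu$-speed} of $f\in\Ham(S^2)$ is
\[
\lim_{n\to\infty}\frac1n\, d_\nu(\alpha,f^n\alpha).
\]

The equator conjecture \cite[Problem 32]{MS} predicted that the Hofer distance between equators is unbounded. Jia and Webb \cite{JW} proved the corresponding statement for the fragmentation norms. For $0<\eps\le\frac12$, they call a curve \emph{$\eps$-balanced} if both of its sides have area at least $\eps$. They join two such curves by an edge if they are disjoint or cross exactly twice, and show that the resulting graph $\cC^\dagger_\eps(S^2)$ is hyperbolic. This gives homogeneous quasimorphisms that vanish on stabilisers of $\eps$-balanced curves. By an argument of Khanevsky \cite{Kha}, the conjecture would follow if one of these were Hofer-Lipschitz, a question that \cite{JW} leaves open. Polterovich and Shelukhin \cite{PS} then proved the conjecture by another route. They found maps of positive Hofer speed, which fix four large discs and braid them.

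This leaves the problem of deciding whether a given map has positive Hofer speed. A general map need not preserve any disc. We solve the problem for all of $\Ham(S^2)$. Suppose that $f$ acts hyperbolically on the graph of equators $\cC^\dagger_{1/2}(S^2)$, whose metric we denote by $d$. We call $f$ \emph{reversible} if there is $R$ such that for every $N$ some $h\in\Ham(S^2)$ satisfies
\[
d(hf^i\alpha,f^{-i}\alpha)\le R\qquad\text{for all }|i|\le N.
\]
Otherwise we call $f$ \emph{chiral}.

\begin{theorem}\label{main}
For $f\in\Ham(S^2)$, the following are equivalent.
\begin{enumerate}[label=\rm(\arabic*)]
\item The Hofer speed of $f$ is positive.
\item The $|\cdot|_A$-speed of $f$ is positive for every $0<A\le\frac12$.
\item The $\nu$-speed of $f$ is positive for some conjugation-invariant norm $\nu$.
\item $f$ acts hyperbolically on $\cC^\dagger_{1/2}(S^2)$ and is chiral.
\item For some $\eps<\frac12$, there is a homogeneous quasimorphism $\varphi$ on $\Ham(S^2)$ that vanishes on stabilisers of $\eps$-balanced curves and has $\varphi(f)\ne0$.
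\end{enumerate}
\end{theorem}

Thus the quasimorphisms of Jia and Webb certify linear Hofer speed with no Lipschitz hypothesis, and together they detect every map that has it. Condition (4) refers only to curves and areas. This has the following consequence, although the Hofer norm is not $C^0$-continuous.

\begin{corollary}\label{open}
The maps of positive Hofer speed form a non-empty $C^0$-open subset of $\Ham(S^2)$. If two elements of $\Ham(S^2)$ are conjugate by a homeomorphism preserving area and orientation, and one has positive Hofer speed, then so does the other.
\end{corollary}

We now turn to the group itself. An element $f$ is \emph{$\nu$-undistorted} if $\bar\nu(f)=\lim\nu(f^n)/n$ is positive. Quasimorphisms are the usual way to prove this, and it is a recurring question, for various groups, whether they always suffice; see \cite{BIP,BGKM}. For the Hofer norm of autonomous maps of $S^2$ they do, by Buhovsky, Feuerstein, Polterovich and Shelukhin \cite{BFPS}. For general maps there is no formal reason for it, since a single commutator can have arbitrarily large Hofer norm \cite{PS}. Let $H<\Ham(S^2)$ be the subgroup of maps supported in the open northern hemisphere.

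\begin{theorem}\label{group}
Let $f\in\Ham(S^2)$.
\begin{enumerate}[label=\rm(\arabic*)]
\item $f$ is undistorted in some conjugation-invariant norm if and only if it has positive stable commutator length.
\item $f$ is undistorted in the Hofer norm if and only if $\Phi(f)\neq0$ for some homogeneous quasimorphism $\Phi$ on $\Ham(S^2)$ that satisfies $|\Phi(h)|\le\|h\|$ for all $h\in H$.
\end{enumerate}
\end{theorem}

In particular, linear Hofer growth forces positive stable commutator length. We do not know whether the converse holds, nor whether sublinear Hofer growth implies bounded growth.

\subsection*{Methodology and outline of proofs.}
The two substantial implications in Theorem~\ref{main} are (3)$\Rightarrow$(4) and (5)$\Rightarrow$(1). Both use the projections of \cite[Section 4]{JW}. In Section~\ref{graphs} we extend these to sets of positive area and to graphs of curves that are balanced with respect to a finite set of points.

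In Section~\ref{axis} we collapse the continua that the axis of a hyperbolic element does not see. The quotient is a sphere on which the maps reversing the axis become equicontinuous. This lets us replace them by maps of finite order, which are bounded in every norm. The quotient is in the spirit of Handel's global shadowing \cite{Han}. Related properness results for fine curve graphs are due to Choi \cite{Choi} and to Hensel and Le Roux \cite{HLR}. Chirality plays a similar role for mapping class groups in \cite{BBF}.

In Section~\ref{lower} we use the Floer theory of a link with $k$ components, due to Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CHMSS}. We take from \cite{PS} the key observation that action bounds the intersection number of a Floer strip with the diagonal, and so bounds the number of half twists by which two braids differ; see also the earlier work of Morabito \cite{Mor}. When there are no invariant discs we must take $k$ large, and each application of the map then creates an error of order $k$ half twists. We absorb this error by averaging over sub-braids with $m\ll k$ strands, a finite version of the construction of Gambaudo and Ghys \cite{GG}. We then correct the average so that it is bounded on the stabiliser of the equator. The theorems are assembled in Section~\ref{proofs}.

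\section{Preliminaries}

Throughout, $G=\Ham(S^2)$, which is the group of all diffeomorphisms preserving $\omega$. Diffeomorphisms preserve orientation, and area forms are positive and have total area $1$.

\subsection{Hyperbolic graphs}
We use the basic geometry of hyperbolic spaces freely \cite{BH}, together with the following facts. In each, the constants in the conclusion depend only on those in the hypothesis.
\begin{enumerate}[label=(H\arabic*)]
\item\label{guess} Suppose that each pair of vertices $x,y$ of a graph lies in a connected subgraph $\cL(x,y)$, that $\cL(x,y)$ has bounded diameter when $d(x,y)\le1$, and that $\cL(x,y)$ always lies in a bounded neighbourhood of $\cL(x,z)\cup\cL(z,y)$. Then the graph is hyperbolic \cite{Bow}.
\item\label{cone} Coning off a family of uniformly quasiconvex subsets of a hyperbolic graph gives a hyperbolic graph \cite[Proposition 2.6]{KR}.
\item\label{rips} Let $Z$ be hyperbolic, and let $Z_L$ be obtained by joining all pairs of vertices at distance at most $L$. Then $Z_L$ is hyperbolic, and every loop of length $r$ in $Z_L$ is a sum, as a $1$-chain, of at most $r$ loops of bounded length. The constants do not depend on $L$. This follows from the four-point condition and Dehn's algorithm.
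\end{enumerate}

\subsection{Quasi-cocycles}
A \emph{quasi-cocycle of defect $D$} on a graph is a real function on pairs of vertices with $q(u,v)=-q(v,u)$ and $|q(u,v)+q(v,w)+q(w,u)|\le D$. The next lemma adapts the optimisation of Epstein--Fujiwara \cite{EF} and Bestvina--Fujiwara \cite{BF}. We will apply it three times.

\begin{lemma}\label{tiles}
Let $Y$ be a $\delta$-hyperbolic graph and let $D>0$. Suppose we are given a set of \emph{tiles}, each an edge path $\tau$ with a real weight $w(\tau)$, such that:
\begin{enumerate}[label=\rm(\alph*)]
\item every edge underlies a tile, and the reverse of a tile, with the opposite weight, is a tile;
\item cutting a tile $\tau$ at an interior vertex gives two paths that underlie tiles whose weights sum to $w(\tau)$ up to an error $D$;
\item if $r$ tiles concatenate to a closed path, their total weight is at most $Dr$.
\end{enumerate}
Then there is a quasi-cocycle $q$ of defect $C(\delta)D$ such that every tile $\tau$ from $u$ to $v$ satisfies
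\[
|q(u,v)-w(\tau)|\le D\,\bigl(2+|\tau|-d(u,v)\bigr).
\]
Isomorphisms of graphs that preserve tiles preserve $q$.
\end{lemma}

\begin{proof}
Rescale so that $D=1$. Give a tile the cost $2+2|\tau|-w(\tau)$. Let $\rho(u,v)$ be the infimal cost of a concatenation of tiles from $u$ to $v$, and put $q(u,v)=\frac12(\rho(v,u)-\rho(u,v))$.

Let $\sigma$ be a concatenation of $r$ tiles from $u$ to $v$, and let $\gamma$ be a geodesic from $u$ to $v$ made of $d=d(u,v)$ edge tiles. By (a) and (c), $w(\sigma)\le w(\gamma)+r+d$. Therefore
\begin{equation}\label{cost}
\mathrm{cost}(\sigma)-\mathrm{cost}(\gamma)\ge 2|\sigma|-5d,
\end{equation}
so $\rho$ is finite. Comparing $\sigma$ with a single tile $\tau$ in the same way gives
\[
2d-1-w(\tau)\le\rho(u,v)\le2+2|\tau|-w(\tau).
\]
This and the same bound for the reverse of $\tau$ give the stated estimate.

Suppose now that $\mathrm{cost}(\sigma)\le\rho(u,v)+1$. Cutting a tile raises the cost by at most $3$. By \eqref{cost}, a subpath of $\sigma$ from $x$ to $y$ therefore has length at most $(5d(x,y)+7)/2$. So $\sigma$ is a uniform quasi-geodesic. If $o$ is close to a geodesic from $u$ to $v$, then $\sigma$ has a vertex $x$ close to $o$. We have $\rho(u,x)+\rho(x,v)\le\rho(u,v)+4$ and $\rho(x,o)+\rho(o,x)\le8d(x,o)$. With the triangle inequality for $\rho$, this shows that $\rho(u,v)-\rho(u,o)-\rho(o,v)$ is bounded in terms of $\delta$. Hence so is $q(u,v)-q(u,o)-q(o,v)$. Taking $o$ to be a centre of a triangle bounds the defect.
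\end{proof}

\subsection{Moser's argument}\label{moser}
Let $\beta,\gamma$ be disjoint or transverse curves. If two area forms give the same area to each component of $S^2\setminus(\beta\cup\gamma)$, then some diffeomorphism preserving $\beta$ and $\gamma$ takes one form to the other. Indeed, the difference of the forms has a primitive that vanishes on the tangent vectors of both curves. In particular, two curves that are disjoint or cross twice can be carried to round circles by one element of $G$.

\subsection{Norms and the hemisphere group}
The group $G$ is simple \cite{Ban}, so it is generated by the conjugates of rotations. Let $|\cdot|$ be the word norm for this generating set. Each rotation is a product of two half-turns. Hence every conjugation-invariant norm satisfies $\nu\le C_\nu|\cdot|$, and every homogeneous quasimorphism of defect $D$ satisfies $|\Phi(g)|\le D|g|$.

Part (1) below is the displacement trick of \cite{BIP}. A decomposition similar to the one in part (2) is used in \cite[Section 2]{PS}.

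\begin{lemma}\label{hemi}
\begin{enumerate}[label=\rm(\arabic*)]
\item If $a,b\in H$, then $|[a,b]|\le4$.
\item There is a finite symmetric set $\Sigma_0\subset G$ such that the orbit map $g\mapsto g\alpha$ is a quasi-isometry from the Cayley graph of $G$ for $\Sigma=H\cup\SO(3)\cup\Sigma_0$ to $\cC^\dagger_{1/2}(S^2)$.
\item There is $C$ such that for every $g\in G$ some $h\in H$ has $|gh^{-1}|\le C(1+d(\alpha,g\alpha))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If the rotation $r$ exchanges the hemispheres, then $[a,rbr^{-1}]=1$. Delete the four letters $r^{\pm1}$.

(2) Elements of $\Sigma$ move $\alpha$ a bounded distance. Let $S$ be the stabiliser of the northern hemisphere. By Section~\ref{moser}, an equator adjacent to $\alpha$ is carried to a great circle by an element of $S$. So it suffices to bound the $\Sigma$-length of elements of $S$.

Fix $p\in\alpha$ and closed discs $U_1,U_2$ of area less than $\frac12$, such that $I=\alpha\setminus\operatorname{int}U_2$ is an arc around $p$ contained in $\operatorname{int}U_1$. The group $S$ is connected, by the theorems of Smale and Moser. So, after composing with a rotation, any $s\in S$ is the end of an isotopy $s_t$ in $S$ that fixes $p$. We normalise all Hamiltonians to vanish on $\alpha$. Cutting off the Hamiltonian of $s_t$ near $p$ gives an isotopy $a_t$ in $S$, supported in $U_1$, such that $a_t^{-1}s_t$ is the identity near $p$. Choose $c\in S$ supported in $U_1$ that stretches a sufficiently short arc around $p$ over $I$. Then $ca_t^{-1}s_tc^{-1}$ is the identity near $I$. Cutting off its Hamiltonian close to $\alpha$ gives a map supported in $U_2$ that agrees with $ca_1^{-1}sc^{-1}$ near $\alpha$. What remains is a product of two maps supported in the open hemispheres. Each factor other than the rotation is conjugated into $H$ by one of finitely many fixed elements of $G$, and these give $\Sigma_0$.

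(3) Delete the letters outside $H$ from a shortest $\Sigma$-word for $g$.
\end{proof}

\section{Balanced curve graphs of measures}\label{graphs}

\subsection{Definitions}
Let $\mu$ be either $\omega$ or the uniform probability measure on a finite set $Q\subset S^2$ of even cardinality. In the second case all curves and arcs avoid $Q$, and we assume $\eps|Q|\geq2$. Equators and $\eps$-balanced curves are defined using $\mu$. We write $\cC_\eps(\omega)=\cC^\dagger_\eps(S^2)$. The graph $\cC_\eps(Q)$ has as vertices the isotopy classes in $S^2\setminus Q$ of $\eps$-balanced curves. Two classes are adjacent if they have representatives meeting in at most two points.

Finitely many classes always have representatives that are pairwise in minimal position, with no triple points. A pair of distinct classes in minimal position is unique up to ambient isotopy \cite[Lemma 2.9]{FM}. For sets of vertices we write $A\approx B$ if the diameter of $A\cup B$ is bounded by a universal constant.

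The first lemma is \cite[Lemma 4.9]{JW}, whose proof works for both kinds of measure.

\begin{lemma}\label{star}
Let $D,E$ be closed discs bounded by transverse equators. If $D\cap E$ is connected or empty, then $d(\partial D,\partial E)\le2$ in $\cC_{1/2}(\mu)$.
\end{lemma}

\begin{proof}
We may assume that the curves cross. The components of $D\setminus E$ and $E\setminus D$ are then bigons, arranged cyclically around the polygon $D\cap E$. Fix a corner $x$ of this polygon. Grow a disc, avoiding $x$, that swallows the bigons in cyclic order starting next to $x$, and then swallows the polygon. It always meets each of $\partial D,\partial E$ in at most one arc. At some moment its measure is $\frac12$.
\end{proof}

\subsection{Projections}
Let $K$ be a piecewise smooth continuum, such as an arc or a disc, with connected complement $U$ and with $\mu(K)<\frac12$. Let $C$ be an equator or a finite union of disjoint arcs, in general position with respect to $K$; arcs may end on $K$. Following \cite[Definition 4.1]{JW}, let $\pi_K(C)$ be the set of equators in $U$ that are transverse to $C$ and meet each component of $C\setminus K$ at most twice. If $C'\subset C$, then $\pi_K(C)\subset\pi_K(C')$.

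We call $C$ \emph{$K$-heavy} if every component of $U\setminus C$ has measure at most $\frac12$. An equator is always $K$-heavy.

\begin{lemma}\label{proj}
\begin{enumerate}[label=\rm(\arabic*)]
\item $\pi_K(C)$ is non-empty. If $C$ is $K$-heavy, then it has diameter at most $8$ in $\cC_{1/2}(\mu)$.
\item If $C$ and $C'$ are disjoint outside $K$, then $\pi_K(C)\cap\pi_K(C')\ne\emptyset$.
\item Let $\beta$ be an equator. Form $K^+$ by attaching to $K$ one end of an arc that meets $\beta$ at most once. Then $\pi_{K^+}(\beta)\approx\pi_K(\beta)$.
\item If two equators $\beta,\gamma$ cross at most twice, then $\pi_K(\beta)\approx\pi_K(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $C$ is an equator disjoint from $K$. Then $\pi_K(C)$ lies within distance $1$ of $C$ and contains arbitrarily small perturbations of $C$. This gives (1) and (2) in that case, which we now exclude.

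(1) Call a component of $C\setminus K$ a \emph{chord} if both of its ends are on $K$. The chords cut the open disc $U$ into regions, whose dual graph is a tree. Thicken this tree to a disc, and grow the disc inside the regions while avoiding the other components of $C\setminus K$. Since $\mu(U)>\frac12$, we reach an element of $\pi_K(C)$.

Now let $C$ be $K$-heavy, and fix two elements of $\pi_K(C)$. By thickening $K$ slightly, we may assume that it is a smooth disc and, if $\mu=\omega$, that no union of regions has measure exactly $\frac12$. Choose a region $U_0$ such that the components $U_1,\dots,U_r$ of $U\setminus\overline{U_0}$ all have measure at most $\frac12$. Since $\mu(U_0)\le\frac12<\mu(U)$, there is $j$ such that the discs $W=\overline{U_0\cup\dots\cup U_j}$ and $V=\overline{U_{j+1}}$ satisfy
\[
\mu(W)\le\tfrac12<\mu(W\cup V).
\]
Grow a thin neighbourhood of $V$ into $W$ until it is a disc $F$ of measure $\frac12$.

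Let $D\subset U$ be the disc bounded by either of our two elements. It meets each chord in at most one arc, so $D\cap W$ and $D\cap V$ are connected or empty. Grow a thin neighbourhood of $W$ into $V$, exhausting $D\cap V$ first, until it is a disc $E$ of measure $\frac12$. Then $D\cap E$ and $E\cap F$ are connected or empty. Lemma~\ref{star} gives $d(\partial D,\partial F)\le4$.

(2) Apply the first paragraph of the proof of (1) to $C\cup C'$.

(3) If the arc misses $\beta$, then $\pi_{K^+}(\beta)\subset\pi_K(\beta)$. So we may assume that it ends on $\beta$. If $\beta$ misses $K$, a perturbation of $\beta$ lies in both projections. Otherwise the arc ends on a chord $e$. It divides one side of $e$ in $U$ into two parts $R_1,R_2$. Let $R_3$ be the other side.

If $\mu(R_2\cup R_3)>\frac12$, then $\pi_{K^+\cup \overline{R_1}}(\beta)$ is non-empty and lies in both projections. The case $\mu(R_1\cup R_3)>\frac12$ is symmetric. So suppose that both measures are at most $\frac12$. If $\mu=\omega$, we may exclude equality by perturbing the arc. Push the frontier of $R_1$ in $U$ slightly into $R_1$. This gives a $K$-heavy chord $e'$ disjoint from $\beta$. Any given element of $\pi_{K^+}(\beta)$ lies in $\pi_K(e')$ if the push is small enough. Now (1) and (2) apply.

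(4) This is clear if both curves miss $K$. Otherwise attach to $K$ at most two arcs, each ending at a crossing point and otherwise missing $\beta\cup\gamma$, so that $\beta$ and $\gamma$ become disjoint outside the enlarged set. Then apply (3) and (2).
\end{proof}

\subsection{Hyperbolicity}

\begin{proposition}\label{hyp}
The graphs $\cC_{1/2}(\mu)$ are connected and hyperbolic, with a universal constant.
\end{proposition}

\begin{proof}
For $\omega$ this is \cite[Theorem 3.2]{JW}, and for $Q$ we follow the same strategy. For distinct classes $\beta,\gamma$ in minimal position, let $\cL(\beta,\gamma)$ be the union of the sets $\pi_b(\gamma)$ and $\pi_c(\beta)$ over all arcs $b\subset\beta$ and $c\subset\gamma$. If $b$ misses $\gamma$, then $\pi_b(\gamma)$ contains the class $\gamma$. If $b$ contains $\beta\cap\gamma$, then it contains the class $\beta$. By Lemma~\ref{proj}(3), a bounded neighbourhood of $\cL(\beta,\gamma)$ is connected, and it has bounded diameter if $\beta$ and $\gamma$ are adjacent. By \ref{guess}, it remains to show that $\pi_b(\gamma)$ is close to $\cL(\beta,\delta)\cup\cL(\gamma,\delta)$ for any third equator $\delta$.

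We use the following observation. Suppose that an equator $\gamma$, with a short interval removed, is not $b$-heavy. Then some equator disjoint from $b$ meets $\gamma$ at most twice. If $b$ meets $\gamma$, this follows by applying Lemma~\ref{proj}(1) to the interval and the complement of the region of measure greater than $\frac12$. Otherwise it is trivial.

If no proper subarc of $\gamma$ is $b$-heavy, the observation shows that $\pi_b(\gamma)$ is close to $\gamma$, and we are done. Otherwise let $c\subset\gamma$ be a minimal $b$-heavy arc. Both of its ends lie on $b$. If we remove a short final piece of $c$, then a region of measure greater than $\frac12$ appears. By Lemma~\ref{proj}(1), this region contains an equator $\zeta$ that meets the removed piece at most twice. So $\zeta\in\pi_b(c)\supset\pi_b(\gamma)$. Sliding the crossings of $\zeta$ off the end of $c$ gives an isotopic curve in $\pi_c(b)$. Hence
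\[
\pi_b(\gamma)\approx\pi_b(c)\approx\pi_c(b).
\]

Now grow an arc $a$ along $\delta$. Since there are no triple points, it cannot become $b$-heavy and $c$-heavy at the same moment. Suppose that it becomes $b$-heavy first. Then some equator $\xi$ misses $a\cup c$, and Lemma~\ref{proj}(2) gives
\[
\pi_b(c)\approx\pi_b(\xi)\approx\pi_b(a)\supset\pi_b(\delta).
\]
If $a$ becomes $c$-heavy first, then in the same way $\pi_c(b)\approx\pi_c(\delta)$. If neither happens, the observation gives an equator $\xi$ that misses $c$ and meets $\delta$ at most twice. Then $\pi_b(c)\approx\pi_b(\xi)\approx\pi_b(\delta)$ by Lemma~\ref{proj}(2) and (4).
\end{proof}

For a compact set $B$, let $X_B\subset\cC_{1/2}(\mu)$ be the set of equators disjoint from $B$. For a vertex $v$ of $\cC_\eps(\mu)$, let $X(v)$ be the set of equators that are equal to $v$ or disjoint from it. If $v$ is not an equator, then $X(v)=X_K$, where $K$ is the smaller disc bounded by $v$.

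\begin{proposition}\label{convex}
The following hold with universal constants.
\begin{enumerate}[label=\rm(\arabic*)]
\item The sets $X(v)$ are quasiconvex. For $\mu=\omega$, so is $X_K$ for every continuum $K$.
\item The inclusion of equators is a quasi-isometry from $\cC_{1/2}(\mu)$, with the sets $X(v)$ coned off, to $\cC_\eps(\mu)$. In particular, $\cC_\eps(\mu)$ is hyperbolic.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take a geodesic of length $l$ between two elements of $X_K$. If $\mu$ is a counting measure, realise its vertices and $\partial K$ in minimal position. Thicken $K$, and fill in its complementary components other than the one of measure greater than $\frac12$. This gives a smooth disc that misses the two endpoints and that we may take transverse to the other vertices. By Lemma~\ref{proj}(4), projecting the geodesic joins the endpoints inside $X_K$ by $l$ steps of bounded size. A shortest such chain is therefore a uniform quasi-geodesic.

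(2) Each $X(v)$ is non-empty and lies within distance $1$ of $v$ in $\cC_\eps(\mu)$. Conversely, let $v,v'$ be adjacent. After a diffeomorphism, which preserves area if $\mu=\omega$, both are round circles. Then $X(v)$ and $X(v')$ both contain round circles, and these are equal or adjacent. Hyperbolicity follows from \ref{cone}.
\end{proof}

\section{The axis of a hyperbolic element}\label{axis}

In this section $\mu=\omega$, the map $f\in G$ acts hyperbolically on $X=\cC_{1/2}(\omega)$, and $\alpha_i=f^i\alpha$. Constants may depend on $f$.

\subsection{Small continua}
By Proposition~\ref{convex}(1), we can fix $R_0\ge2$ with the following property. For every $R$ there is $c(R)$ such that, if $K$ is a continuum and $X_K$ comes within $R$ of both $\alpha_i$ and $\alpha_j$, then it comes within $R_0$ of $\alpha_l$ whenever $i+c(R)\le l\le j-c(R)$.

We call a compact set $B$ \emph{$N$-small} if $X_B$ comes within $R_0$ of $\alpha_i$ for all $|i|\le N$. A point is $N$-small for every $N$. By thickening and filling in, an $N$-small continuum lies in the interior of an $N$-small closed disc.

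\begin{lemma}\label{union}
There is a constant $c$ such that the following hold for all $N\ge c$.
\begin{enumerate}[label=\rm(\arabic*)]
\item If $K$ is an $N$-small continuum and $B$ is $N$-small, then the component of $K\cup B$ containing $K$ is $(N-c)$-small.
\item There is $r(N)>0$ such that the closed $r(N)$-neighbourhood of any $N$-small continuum is $(N-c)$-small.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $\delta_\pm\in X_K$ and $\gamma_\pm\in X_B$ within $R_0$ of $\alpha_{\pm N}$. Enlarge $K$ to a generic smooth disc missing $\delta_\pm$, and $B$ to a generic compact subsurface missing $\gamma_\pm$. Discard the components of $B\setminus K$ that do not reach $K$, so that $K\cup B$ is connected. By Lemma~\ref{proj}(4), $\pi_K(\gamma_\pm)$ is boundedly close to $\delta_\pm$, hence to $\alpha_{\pm N}$.

We claim that some complementary component of $K\cup B$ has area greater than $\frac12$. Suppose not, and let $C$ be the union of the chords in $\partial B\setminus K$. A component of $S^2\setminus(K\cup C)$ is either a complementary component of $K\cup B$, or a component of $B\setminus K$ with some such complementary components filled in. The equator $\gamma_+$ misses $B$, and cannot lie in an open disc of area at most $\frac12$. So it misses every component of the second kind, and these too have area at most $\frac12$. Thus $C$ is $K$-heavy. Lemma~\ref{proj}(2) then gives $\pi_K(\gamma_+)\approx\pi_K(C)\approx\pi_K(\gamma_-)$, which is impossible for large $N$.

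Let $K'\supset K\cup B$ be the complement of the large component. Since $\gamma_\pm$ misses $B$, each component of $\gamma_\pm\setminus K$ either lies in $K'$ or is a component of $\gamma_\pm\setminus K'$. Hence $\emptyset\ne\pi_{K'}(\gamma_\pm)\subset\pi_K(\gamma_\pm)$. So $X_{K'}$ comes boundedly close to $\alpha_{\pm N}$, and the choice of $R_0$ finishes the proof.

(2) For small $r$, cover $S^2$ by round discs of radius $2r$ so that every set of diameter at most $r$ lies in one of them. We can do this with a universally bounded number of families, such that in each family the concentric discs of radius $10r$ are disjoint. Let $B$ be the union of one family.

We claim that $B$ is $N$-small once $r$ is small. Let $D$ be a disc bounded by $\alpha_i$, where $|i|\le N$. Add to $D$ the discs of $B$ that meet $\alpha_i$, and thicken the result slightly. This gives a disc whose boundary misses $B$ and whose area is $\frac12+O(r)$. Restore the area by cutting one notch into $D\setminus B$. The new disc meets $D$ in a connected set, so its boundary is within distance $2$ of $\alpha_i$ by Lemma~\ref{star}. This proves the claim. Now apply (1) to each family in turn, and enlarge $c$.
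\end{proof}

\subsection{A monotone factor}

\begin{proposition}\label{factor}
There are a map $\Pi\colon S^2\to S^2$, which is a uniform limit of diffeomorphisms, and a homeomorphism $\bar f$ with $\Pi f=\bar f\Pi$, such that:
\begin{enumerate}[label=\rm(\alph*)]
\item for every $\delta>0$ there is $N$ such that $\operatorname{diam}\Pi(K)<\delta$ for every $N$-small continuum $K$;
\item for every $N$ there is $\delta>0$ such that every set $B$ with $\operatorname{diam}\Pi(B)<\delta$ lies in an $N$-small disc.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $x\sim y$ if for every $N$ some $N$-small continuum contains both points. This is an $f$-invariant equivalence relation by Lemma~\ref{union}(1). Lemma~\ref{union}(2) gives the following.
\begin{enumerate}
\item[$(*)$] If $x_N,y_N$ lie in a common $N$-small continuum, and converge to $x,y$ along some sequence $N\to\infty$, then $x\sim y$.
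\end{enumerate}
In particular the relation is closed.

Let $A$ be an equivalence class. By Lemma~\ref{union}(1), a finite $r(N)$-net of $A$ lies in an $N$-small continuum. By Lemma~\ref{union}(2), $A$ then lies in the interior of an $(N-c)$-small disc $D_N$. By $(*)$, each neighbourhood of $A$ contains $D_N$ for all large $N$. So $A$ is a nested intersection of closed discs. Moore's theorem \cite[Section 25]{Dav} now says that $S^2/{\sim}$ is a sphere, and that the quotient map $\Pi$ is a uniform limit of homeomorphisms, hence of diffeomorphisms. Property (a) follows from $(*)$. Property (b) follows from the existence of the discs $D_N$ and compactness of the quotient.
\end{proof}

The measure $\bar\omega=\Pi_*\omega$ has full support. Each fibre of $\Pi$ lies in a closed disc missing an equator, so every atom of $\bar\omega$ has mass less than $\frac12$. By compactness, there is $\eps<\frac12$ such that
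\begin{equation}\label{atoms}
\bar\omega(B)<\eps\quad\text{for every Borel set $B$ of sufficiently small diameter.}
\end{equation}

\subsection{The chiral case}

\begin{proposition}\label{chiral}
If $f$ is chiral, then it satisfies condition {\rm(5)} of Theorem~\ref{main}.
\end{proposition}

\begin{proof}
Take $\eps$ as in \eqref{atoms}. By Proposition~\ref{factor}(a), there is $N$ such that no disc of area at least $\eps$ is $N$-small. Apply this to the translates under $\langle f\rangle$ of the smaller disc bounded by an $\eps$-balanced curve $v$. It follows that the quasiconvex sets $X(v)$ have uniformly bounded closest-point projections to the axis $(\alpha_i)$. By Proposition~\ref{convex}(2), closest-point projection to the axis in $X$ is therefore coarsely Lipschitz for the metric of $\cC_\eps(\omega)$. So $f$ acts hyperbolically on $\cC_\eps(\omega)$.

Suppose that elements of $G$ carry arbitrarily long segments of the axis, with reversed orientation, into a fixed neighbourhood of the axis in $\cC_\eps(\omega)$. The ends of the translated segments then have projections to the axis in $X$ that are far apart and in reversed order. So these segments fellow-travel long pieces of the axis in $X$ as well, in the reverse direction. Now $d(\alpha_i,\alpha_j)$ differs by a bounded amount from $|i-j|$ times the translation length. Multiplying the elements on both sides by powers of $f$ therefore shows that $f$ is reversible, which is a contradiction.

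Thus $f\not\sim f^{-1}$ on $\cC_\eps(\omega)$, in the sense of Bestvina and Fujiwara. By \cite[Proposition 5]{BF}, one of their counting quasimorphisms is unbounded on $\langle f\rangle$. Its homogenisation vanishes on vertex stabilisers \cite[Proposition 5.8]{JW}.
\end{proof}

\subsection{The reversible case}
By a \emph{grid} we mean a tiling of the target of $\Pi$ by two polar caps and by rectangles bounded by parallels and meridians, whose edges have $\bar\omega$-measure zero. There are arbitrarily fine grids, and they can be chosen invariant under a given rotation of finite order.

\begin{lemma}\label{close}
There is $C$ such that, if $w_N\in G$ and $\Pi w_N\to\Pi$ uniformly, then $\limsup_N d(w_N\alpha_i,\alpha_i)\le C$ for every $i$.
\end{lemma}

\begin{proof}
The hypothesis also holds for $f^{-i}w_Nf^i$, so we may take $i=0$. By \eqref{atoms}, there is a grid in which any two adjacent tiles have total $\bar\omega$-measure less than $\frac12$. Order the tiles in a spiral from one cap to the other. Divide them into three discs: the longest initial run of measure less than $\frac12$, the next two tiles, and the remainder. After smoothing the edges, these are the faces of a theta graph. There is $\delta>0$ such that the closed $\delta$-neighbourhood of each face has measure less than $\frac12$.

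Let $K$ be one closed face and $e$ the edge not contained in it. Let $e'$ be a disjoint parallel copy of $e$, also ending on $K$, and let $K\subset K^+\subset K^{++}$ be collar neighbourhoods. We make all these choices at a scale much smaller than $\delta$. Every diffeomorphism $w$ sufficiently $C^0$-close to the identity has three properties: $wK\subset K^+$; $we\cap e'=\emptyset$; and all components of $we\setminus K^+$ except one lie in $K^{++}$.

Identify the two spheres by a fixed diffeomorphism very close to $\Pi$. Then the $\delta$-neighbourhoods of the faces have $\omega$-area less than $\frac12$, so $e$ and $e'$ are $K$-heavy. Moreover $w=w_N$ has the three properties for large $N$. Perturb $K^+$ to be transverse to $we$. Form $K'\subset K^{++}$ by adding to $K^+$ the components of $we\setminus K^+$ that lie in $K^{++}$, and filling in. An element of $\pi_{K'}(we)$ misses $K^+$ and meets $we$ at most twice. So it lies in both $\pi_{wK}(we)=w\pi_K(e)$ and $\pi_{K^+}(we)$. By Lemma~\ref{proj},
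\[
w\pi_K(e)\approx\pi_{K^+}(we)\approx\pi_{K^+}(e')\subset\pi_K(e').
\]
The sets $\pi_K(e)$ and $\pi_K(e')$ are bounded and do not depend on the sequence $(w_N)$. This bounds $d(w\alpha,\alpha)$.
\end{proof}

\begin{proposition}\label{reverse}
If $f$ is reversible, there is $C$ such that for every $n$ some conjugate $u\in G$ of a rotation satisfies $d(u\alpha,\alpha)\le C$ and $d(u\alpha_n,\alpha_{-n})\le C$.
\end{proposition}

\begin{proof}
\emph{Step 1: a limit of finite order.} Choose $h_N$ with $d(h_N\alpha_i,\alpha_{-i})\le R$ for $|i|\le N$. Fix $j$. The map $h_N^{2j}$ moves each of these $\alpha_i$ by at most $2|j|R$. So, away from the ends of the segment, it acts as a shift $\alpha_i\mapsto\alpha_{i+s}$, up to an error independent of $j$ and $N$, with $s$ bounded in terms of $j$. It commutes with $h_N$, so $\alpha_s$ is boundedly close to $\alpha_{-s}$. Hence $s$ is bounded independently of $j$ when $N$ is large. So there is $R'$ such that
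\begin{equation}\label{powers}
\limsup_{N\to\infty} d\bigl(h_N^j\alpha_i,\alpha_{(-1)^ji}\bigr)\le R'\qquad\text{for all }i,j\in\mathbb Z.
\end{equation}
It follows that there is $c'$ such that, for fixed $j$ and $M$ and for large $N$, the map $h_N^j$ sends $(M+c')$-small continua to $M$-small continua.

By Proposition~\ref{factor}, for every $\delta>0$ there is then $\delta'>0$, independent of $j$, with the following property. For large $N$, if $\Pi x$ and $\Pi y$ are $\delta'$-close, then $\Pi h_N^jx$ and $\Pi h_N^jy$ are $\delta$-close. The Arzel\`a--Ascoli argument gives a subsequence along which $\Pi h_N^j\to r_j\Pi$ uniformly for every $j$, where the maps $r_j$ are equicontinuous. Passing to the limit shows that $r_ir_j=r_{i+j}$. So $r=r_1$ is a homeomorphism that preserves orientation and $\bar\omega$, and has equicontinuous iterates. By Ker\'ekj\'art\'o's theorem \cite{Kol}, it is a rotation in suitable coordinates on the target.

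Some sequence of odd powers of $r$ converges to a rotation $\rho$ of finite order, which also preserves $\bar\omega$. We replace $(h_N)$ by a diagonal sequence of odd powers. Then $\Pi h_N\to\rho\Pi$, and \eqref{powers} still holds for $j=1$.

\emph{Step 2: lifting $\rho$.} We find conjugates $u_N\in G$ of rotations with $\Pi u_N\to\rho\Pi$. Take a fine $\rho$-invariant grid, and then a diffeomorphism $\psi$ very close to $\Pi$. Let $\omega'$ be the average of $\psi_*\omega$ over $\langle\rho\rangle$. The areas of each tile for $\psi_*\omega$ and for $\omega'$ are as close as we wish to its $\bar\omega$-measure, which is positive. We make the two areas agree by pushing small amounts of area across edges. This can be done inside disjoint discs, each contained in two adjacent tiles. The Oxtoby--Ulam theorem \cite{OU}, applied in each tile, then makes the two measures agree.

We have changed $\psi$, by a few times the mesh of the grid, into a homeomorphism taking $\omega$ to $\omega'$. Approximate this by a diffeomorphism $\psi'$ with the same property \cite{Sik}. Then $u=\psi'^{-1}\rho\psi'$ lies in $G$, and is conjugate in $G$ to a rotation by the equivariant Moser argument. Moreover $\Pi u$ is close to $\psi'u=\rho\psi'$, hence to $\rho\Pi$. Finer and finer grids give the sequence $u_N$.

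\emph{Step 3.} The maps $w_N=u_N^{-1}h_N$ satisfy $\Pi w_N\to\Pi$. By Lemma~\ref{close}, $u_N\alpha_i$ is boundedly close to $h_N\alpha_i$, and so to $\alpha_{-i}$, once $N$ is large in terms of $i$. The bound does not depend on $i$.
\end{proof}

We record the conclusion for an arbitrary element of $G$.

\begin{corollary}\label{upper}
If $f\in G$ does not satisfy condition {\rm(4)} of Theorem~\ref{main}, then there are $h_n\in H$ with $|f^{2n}h_n^{-1}|=o(n)$.
\end{corollary}

\begin{proof}
If $f$ is not hyperbolic, then $d(\alpha,f^{2n}\alpha)=o(n)$ and Lemma~\ref{hemi}(3) applies. If $f$ is reversible, take $u$ as in Proposition~\ref{reverse}. The element $f^nuf^nu^{-1}$ moves $\alpha$ a bounded distance, and is within $|\cdot|$-distance $2$ of $f^{2n}$. Lemma~\ref{hemi}(3) then gives a bound independent of $n$.
\end{proof}

\section{From quasimorphisms to Hofer distance}\label{lower}

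In this section we prove the following.

\begin{theorem}\label{hofer}
Let $\eps<\frac12$, and let $\varphi$ be a homogeneous quasimorphism on $G$ that vanishes on stabilisers of $\eps$-balanced curves. If $\varphi(f)\ne0$, then $f$ has positive Hofer speed.
\end{theorem}

We may increase $\eps$ slightly, so we assume that it is irrational. \emph{In this section, the constants implicit in $O(\cdot)$ depend only on $\varphi$.} In particular, they do not depend on any diffeomorphism or on the number of marked points.

\subsection{Quasi-cocycles on configurations}
Fix an even integer $m$ and $\eps'\in\{\eps,\frac12\}$. An \emph{$m$-point quasi-cocycle} is a family of quasi-cocycles $q_Q$ on the graphs $\cC_{\eps'}(Q)$, where $|Q|=m$. We require that diffeomorphisms carry these to one another, and that the defect and the values on edges are $O(1)$.

The round circles form a subset of diameter at most $1$ in $\cC_{\eps'}(Q)$. Choose a round equator $o_Q$ for each $Q$. For a diffeomorphism $g$, put
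\[
q(g,Q)=q_Q(g^{-1}o_{gQ},o_Q).
\]
This depends only on the isotopy class of $g$ relative to $Q$, and
\begin{equation}\label{add}
q(g_2g_1,Q)=q(g_2,g_1Q)+q(g_1,Q)+O(1).
\end{equation}
A path of configurations starting at $Q$ extends to an ambient isotopy. Its time-one map is well defined up to isotopy relative to $Q$, so we can also evaluate $q$ on such paths.

\begin{lemma}\label{basic}
\begin{enumerate}[label=\rm(\arabic*)]
\item If $g$ lies in a certain fixed $C^1$-neighbourhood of the identity, then $d(g^{-1}o_{gQ},o_Q)\le2$ for every $Q$. Hence for every $g$ there is $L(g)\geq 1$, independent of $m$ and $Q$, with $d(g^{-1}o_{gQ},o_Q)\le L(g)$.
\item If $g$ is a half twist or a power of a Dehn twist of $(S^2,Q)$, then $q(g,Q)=O(1)$.
\item The value of $q$ on a path that moves one point along an arc of a round circle is $O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The curve $g^{-1}o_{gQ}$ is $C^1$-close to a round circle at its own scale. So there is an open set of points $x$ such that every great circle through $x$ crosses it exactly twice. For generic $x$, one of these great circles bisects $Q$. A general $g$ is a product of finitely many such maps.

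(2) The map $g$ fixes an equator $v$, so $q(g,Q)=q_Q(g^{-1}o_Q,v)+q_Q(v,o_Q)+O(1)$. The first two terms cancel.

(3) After a small homotopy, and at the cost of $O(1)$ by (1), the circle contains no other point of $Q$. It is then disjoint from a round equator, which the motion preserves.
\end{proof}

\subsection{Discretising the quasimorphism}
The comparison of a fine graph with the graphs of punctured surfaces goes back to Bowden, Hensel and Webb \cite{BHW}. We need it for quasi-cocycles, with uniform defect. We identify a finite set with its uniform probability measure.

\begin{lemma}\label{discrete}
Let $g\in G$. There is a neighbourhood $\mathcal U$ of $\omega$ in the weak topology with the following property. For every large even $m$, there is an $m$-point quasi-cocycle $q$ on the graphs $\cC_\eps(Q)$ such that $q(g,Q)=\varphi(g)+O(1)$ for all $Q\in\mathcal U$.
\end{lemma}

\begin{proof}
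Let $\omega'$ be any area form. For each curve $u$ that is $\eps$-balanced for $\omega'$, choose a symplectomorphism $g_u\colon(S^2,\omega)\to(S^2,\omega')$ taking a round circle to $u$. Put $\varphi_{\omega'}(u,v)=\varphi(g_u^{-1}g_v)$. Since $\varphi$ vanishes on rotations and on stabilisers, other choices change this by $O(1)$. It is a quasi-cocycle of defect $O(1)$ on $\cC_\eps(\omega')$, and its values on edges are $O(1)$ by Section~\ref{moser}. Also $\varphi_\omega(g^{-1}\alpha,\alpha)=\varphi(g)+O(1)$.

A balanced curve is within distance $2$ of its balanced $C^1$-small perturbations, because one equator crosses them all twice. Take a geodesic from $g^{-1}\alpha$ to $\alpha$ in $\cC_\eps(\omega)$. Perturb it to a path $v_0,\dots,v_l$ of pairwise transverse curves whose sides have area greater than $\eps$, keeping $gv_0$ and $v_l$ round. Then $d(v_i,v_j)\ge|i-j|-4$.

Call a finite set \emph{good} if it misses all the $v_i$, and gives each component of $S^2\setminus\bigcup v_i$ a measure within $\theta$ of its area. Here $\theta>0$ is small in terms of the $v_i$ only. In particular, a good set meets every such component, and all the $v_i$ are $\eps$-balanced for it. We define tiles in $\cC_\eps(Q)$ of two kinds:
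\begin{itemize}
\item every edge, with weight $0$;
\item every path $(\psi v_i,\dots,\psi v_j)$ with $i\ne j$, with weight $\varphi_\omega(v_i,v_j)$, where $\psi$ is a diffeomorphism such that $\psi^{-1}Q$ is good.
\end{itemize}
Conditions (a) and (b) of Lemma~\ref{tiles} hold with $D=O(1)$.

Now take finitely many tiles, and realise all their vertices by curves that are pairwise in minimal position. Choose an area form $\omega'$ almost all of whose mass is spread equally over tiny discs around the points of $Q$. As $\eps$ is irrational, all these curves are $\eps$-balanced for $\omega'$, and adjacent classes give adjacent curves.

Let $u,v$ be the curves realising the ends of a tile $\tau$ of the second kind. The pair $(\psi v_i,\psi v_j)$ is in minimal position, since each complementary component contains a point of $Q$. So it is ambient isotopic to $(u,v)$ relative to $Q$. Thus $(u,v,\omega')$ is diffeomorphic to $(v_i,v_j,\omega'')$, where $\omega''$ gives the complementary components almost the same areas as $\omega$ does. By Section~\ref{moser}, we may take $\omega''$ to be $C^\infty$-close to $\omega$. By Moser's theorem, $(u,v,\omega')$ is then symplectomorphic to a $C^1$-small perturbation of $(v_i,v_j)$ in $(S^2,\omega)$. Hence
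\[
\varphi_{\omega'}(u,v)=w(\tau)+O(1)\qquad\text{and}\qquad d_{\cC_\eps(\omega')}(u,v)\ge|\tau|-8.
\]
The first estimate also holds for edges. Since $\varphi_{\omega'}$ is a quasi-cocycle, it gives condition (c). If we include among our tiles the edges of a geodesic between the ends of $\tau$, the second estimate gives $d_{\cC_\eps(Q)}(u,v)\ge|\tau|-8$.

Lemma~\ref{tiles} and Proposition~\ref{convex} now give an $m$-point quasi-cocycle that agrees with the weight of every tile up to $O(1)$. For good $Q$, the tile $(v_0,\dots,v_l)$ shows that $q(g,Q)=\varphi(g)+O(1)$. Any $Q$ close enough to $\omega$ becomes good after an arbitrarily small perturbation, which changes $q(g,Q)$ by $O(1)$.
\end{proof}

\subsection{Averaging over subsets}
Let $q$ be as in Lemma~\ref{discrete}, and let $P$ be a set of even cardinality $k\ge m$. For a diffeomorphism $a$, put
\[
\Psi(a,P)=\mathbb E\,q(a,Q),
\]
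where $Q$ is a uniformly random $m$-element subset of $P$. Then $\Psi$ satisfies \eqref{add}. The gain is that it is very insensitive to half twists.

\begin{lemma}\label{bands}
If $a$ is a product of $b$ half twists of $(S^2,P)$, of either sign, then $\Psi(a,P)=O(1+mb/k)$.
\end{lemma}

\begin{proof}
Write $a=\tau_b\cdots\tau_1$ and $Q_i=\tau_{i-1}\cdots\tau_1Q$. Each $Q_i$ is uniformly distributed. Call $i$ \emph{active} if $Q_i$ contains one of the two points exchanged by $\tau_i$. This has probability at most $2m/k$. If $i$ is not active, then $\tau_i$ is isotopic to the identity relative to $Q_i$. So \eqref{add} gives
\[
q(a,Q)=O(1)+\sum_{i\text{ active}}\bigl(q(\tau_i,Q_i)+O(1)\bigr).
\]
The involution $Q_i\mapsto\tau_iQ_i$ preserves the event that $i$ is active. By Lemma~\ref{basic}(2),
\[
q(\tau_i,Q_i)+q(\tau_i,\tau_iQ_i)=q(\tau_i^2,Q_i)+O(1)=O(1).
\]
So each $i$ contributes $O(m/k)$ to the expectation.
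\end{proof}

The average $\Psi$ need not be bounded on the stabiliser of an equator of $P$, since that equator is not balanced for every subset $Q$. The next lemma corrects this.

\begin{lemma}\label{correct}
Let $g\in G$. There are an even integer $m$ and a weak neighbourhood $\mathcal V$ of $\omega$ such that the following hold for every even $k\ge m$, with $q$ as in Lemma~\ref{discrete}.
\begin{enumerate}[label=\rm(\arabic*)]
\item $\Psi(g,P)=\varphi(g)+O(1)$ for all $P\in\mathcal V$.
\item There is a $k$-point quasi-cocycle $\hat q$ on the graphs $\cC_{1/2}(P)$ such that $\hat q(g,P)=\Psi(g,P)+O(1)$ for \emph{all} $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L=L(g)$. Then $q(g,Q)=O(L)$ for all $Q$, and so also $\varphi(g)=O(L)$.

(1) By Chebyshev's inequality, if $m$ is large and $P$ is close to $\omega$, then $Q\in\mathcal U$ with probability at least $1-1/L$.

(2) By the same inequality, a given equator of $P$ fails to be $\eps$-balanced for $Q$ with probability at most $p=1/(m(1-2\eps)^2)$. We take $m$ so large that $pL^2\le1$. Let $Z=\cC_{1/2}(P)$. Give an oriented edge $(u,v)$ of $Z_L$ the weight
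\[
w(u,v)=\mathbb E\,q_Q(u,v),
\]
where $q_Q(u,v)$ is replaced by $0$ unless $u$ and $v$ define vertices of $\cC_\eps(Q)$ at distance at most $L$. Every term in this average is $O(L)$.

Consider a loop of bounded length in $Z_L$, and fill in its edges by geodesics of $Z$. Outside an event of probability $O(pL)$, all the resulting vertices are $\eps$-balanced for $Q$. In that case no term is replaced, and the sum of $q_Q$ around the loop is $O(1)$. So the loop has weight $O(1+pL^2)=O(1)$. By \ref{rips} and Proposition~\ref{hyp}, Lemma~\ref{tiles} applies to $Z_L$, with the edges as tiles and $D=O(1)$. It gives a $k$-point quasi-cocycle $\hat q$ that equals $w+O(1)$ on the edges of $Z_L$.

Finally, apply the same argument to a geodesic from $g^{-1}o_{gP}$ to $o_P$. Since $o_{gP}$ and $o_P$ are round, we get $q_Q(g^{-1}o_{gP},o_P)=q(g,Q)+O(1)$ outside an event of probability $O(pL)$. Hence $w(g^{-1}o_{gP},o_P)=\Psi(g,P)+O(1)$.
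\end{proof}

\subsection{Link Floer theory}
Let $\eta>0$. A union of $k$ disjoint circles in $S^2$ is \emph{$\eta$-monotone} if there is $\lambda$ such that each complementary region with $j$ boundary circles has area $\lambda-2\eta(j-1)$. Summing over the regions gives $(k+1)\lambda=1+2\eta(k-1)$. Let $T\subset\Sym^k(S^2)$ be the torus of configurations with one point on each circle, and let $\Delta\subset\Sym^k(S^2)$ be the diagonal. A \emph{chord} of a Hamiltonian on $S^2$, with time-one map $a$, is the trajectory of a configuration $x\in T$ with $ax\in T$. We denote it by $(a,x)$.

We use the following facts from \cite[Sections 6 and 7]{CHMSS}. See also \cite[Section 3]{PS} for the action estimate with the diagonal term retained.
\begin{enumerate}[label=(F\arabic*)]
\item\label{f1} For a generic Hamiltonian $\cH$ there is a complex $CF(\cH)$, generated by capped chords and filtered by an action $\mathcal A$. Its homology has a distinguished non-zero class, the unit. We write $c(\cH)$ for the infimal action of a cycle representing the unit. This is $k$ times the link spectral invariant.
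\item\label{f2} There are products $CF(\cH)\otimes CF(\cH')\to CF(\cH\#\cH')$ and continuation maps $CF(\cH)\to CF(\cH')$, and they preserve units. They count discs $u$ in $\Sym^k(S^2)$ that are holomorphic near $\Delta$. The boundary of $u$ consists of the input and output chords, joined by paths in $T$. Up to an arbitrarily small error,
\[
\mathcal A(\text{output})\le\sum\mathcal A(\text{inputs})-\eta\,u\cdot\Delta+\kappa,
\]
where $\kappa=0$ for products and $\kappa=k\int_0^1\max(\cH'_t-\cH_t)\,dt$ for continuation maps.
\item\label{f3} $c(\cH\#\cH')\ge c(\cH)+c(\cH')-(k+1)\lambda$. This is the defect bound in the proof of \cite[Theorem 7.6]{CHMSS}. The constant is the $\eta$-weighted area of a line in $\Sym^k(S^2)=\mathbb{CP}^k$.
\end{enumerate}
As in \cite[Section 4]{PS}, the intersections of $u$ with $\Delta$ are positive, and they can be resolved into $u\cdot\Delta$ transverse intersections with the smooth part of $\Delta$. So the mapping class defined by the boundary of $u$ is a product of $u\cdot\Delta$ half twists.

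We need links that equidistribute and have $\eta$ of order $1/k$. Links of disjoint small discs only allow $\eta$ of order $1/k^2$, so we nest the circles along binary trees.

\begin{lemma}\label{link}
For $k=2(2^r-1)$ with $r\geq 2$, and $\eta=1/(8k)$, there are $\eta$-monotone links with the following properties.
\begin{enumerate}[label=\rm(\arabic*)]
\item The link misses $\alpha$ and has $k/2$ circles on each side of it.
\item As $r\to\infty$, the configurations in $T$ converge weakly to $\omega$, uniformly.
\item Every path in $T$ has $\Psi=O(m)$ and $\hat q=O(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\lambda>1/(k+1)>4\eta$, the area prescribed for a region with at most three boundary circles is positive. Cut $S^2$ along a meridian, and use cylindrical coordinates to identify it with the open unit square, preserving area. Then $\alpha$ is the middle horizontal line. Shrink the two halves of the square to obtain two rectangles. Inside each rectangle form two more, by bisecting its longer side and shrinking the halves. Continue for $r$ generations, choosing the amounts of shrinking so that all regions have the prescribed areas. Finally, smooth the corners very slightly, keeping the areas.

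Property (1) is clear. For fixed $j$, the rectangles of generation $j$ converge to a dyadic subdivision of the square, and each contains a proportion tending to $2^{-j}$ of the circles. This gives (2).

For (3), homotope the path so that the points move one at a time. Inside a thin neighbourhood of its circle, the motion of a point is homotopic to some number of full turns followed by a bounded number of arcs of parallels and meridians. The full turns give a product of two powers of Dehn twists. So by Lemma~\ref{basic}(2) and (3), each point of $Q$ contributes $O(1)$ to $q$, and each point of $P$ contributes $O(1)$ to $\hat q$.
\end{proof}

Combining \eqref{add} with Lemmas~\ref{basic}(2), \ref{bands} and \ref{link}(3), we see that every disc in \ref{f2} satisfies
\begin{align}
\Psi(\text{output})&=\sum\Psi(\text{inputs})+O\Bigl(m+\frac mk\,u\cdot\Delta\Bigr),\label{disc1}\\
\hat q(\text{output})&=\sum\hat q(\text{inputs})+O(k+u\cdot\Delta).\label{disc2}
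\end{align}

\subsection{Proof of Theorem~\ref{hofer}}
We may assume that $\varphi(f)>0$. We make four choices, in this order: a power $g=f^t$; the integer $m$ given by Lemma~\ref{correct}; a power $F=g^M$; and a link from Lemma~\ref{link}. The integers $t$ and $M$ will be specified at the end. We take $k\ge m$ so large that $g^ix\in\mathcal V$ for all $x\in T$ and $0\le i<M$. By \eqref{add} and Lemma~\ref{correct}, for all $x,y\in T$ and all $n\ge1$,
\begin{align}
\Psi(F,x)&=M\varphi(g)+O(M),\label{signal}\\
\Psi(F^n,y)&=\hat q(F^n,y)+O(nM).\label{compare}
\end{align}

Fix $n$, and let $d_n$ be the Hofer distance between $\alpha$ and $F^n\alpha$. Let $\cH$ generate $F$, and let $\cH_n=\cH\#\cdots\#\cH$ generate $F^n$. There is a Hamiltonian $\cH'$ whose time-one map $h$ preserves $\alpha$, with
\[
\int_0^1\operatorname{osc}(\cH'_t-\cH_{n,t})\,dt<d_n+1.
\]
By Lemma~\ref{link}(1), $\alpha$ is a round equator for every configuration in $T$. So every chord of $\cH'$ satisfies
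\begin{equation}\label{stab}
\hat q(h,z)=O(1).
\end{equation}
Now perturb $\cH$ and $\cH'$ very slightly, so that all the complexes below are defined. By Lemma~\ref{basic}(1), this does not affect \eqref{signal}--\eqref{stab}.

Take a cycle in $CF(\cH)$ that represents the unit and has action at most $c(\cH)+1$. Multiply $n$ copies of it to get a cycle in $CF(\cH_n)$. Then apply the continuation maps to $CF(\cH')$ and back, $k$ times over. The result represents the unit. Since $(k+1)\lambda\le2$, it contains by \ref{f3} a generator of action at least
\[
c(\cH_n)\ge nc(\cH)-2n.
\]
Trace this generator back through the maps. We obtain a chain of $n-1$ product discs and $2k$ continuation discs, which starts from $n$ chords $(F,x_1),\dots,(F,x_n)$. Each round trip contributes at most $k(d_n+1)$ to the sum of the constants $\kappa$. Summing the inequalities in \ref{f2} along the chain gives
\[
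\eta\sum u\cdot\Delta\le E,\qquad\text{where }E=4n+k^2(d_n+1).
\]
Thus $\sum u\cdot\Delta\le8kE$. All the terms are non-negative, so one of the $k$ discs from $\cH_n$ to $\cH'$ has $u\cdot\Delta\le8E$. Let $(F^n,y)$ be its input. By \eqref{disc2} and \eqref{stab},
\[
\hat q(F^n,y)=O(E).
\]
On the other hand, summing \eqref{disc1} over the discs that precede this input gives
\[
\Psi(F^n,y)=\sum_{j=1}^n\Psi(F,x_j)+O(mE).
\]
Insert these two estimates in \eqref{compare}, and use \eqref{signal}. We obtain
\[
nM\bigl(\varphi(g)-C\bigr)\le Cm\bigl(4n+k^2(d_n+1)\bigr),
\]
where the positive integer $C$ depends only on $\varphi$.

We now specify the choices. Take $t$ with $\varphi(g)=t\varphi(f)\ge C+1$, and take $M=8Cm$. Then $d_n\ge4n/k^2-1$ for all $n$. So $F$, and hence $f$, has positive Hofer speed.\qed

\section{Proofs of the main theorems}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
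Each of (1) and (2) implies (3). If (4) fails, then Corollary~\ref{upper} gives
\[
d_\nu(\alpha,f^{2n}\alpha)\le\nu(f^{2n}h_n^{-1})=o(n)
\]
for every $\nu$, so (3) fails. Proposition~\ref{chiral} shows that (4) implies (5), and Theorem~\ref{hofer} shows that (5) implies (1).

That (5) implies (2) is the argument of \cite[Section 6]{JW}. A map supported in a disc of area at most $\frac12$ preserves an $\eps$-balanced curve. So $|\varphi(g)|\le D|g|_A$, where $D$ is the defect of $\varphi$. If $g\alpha=f^n\alpha$, then $|\varphi(g)|\ge n|\varphi(f)|-D$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{open}]
The quasimorphisms in (5) vanish on maps supported in small discs. By \cite[Theorem 3 and Proposition 2]{EPP}, they are therefore $C^0$-continuous, and they extend to homogeneous quasimorphisms on the group of homeomorphisms preserving area and orientation. The extensions are conjugation-invariant. Non-zero examples exist by \cite[Theorem 1.2]{JW}.
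\end{proof}

For Theorem~\ref{group} we need one more use of hyperbolicity, which produces quasimorphisms from a norm.

\begin{proposition}\label{extend}
For every conjugation-invariant norm $\nu$ on $G$ there is a constant $D_\nu$ with the following property. For every $h\in H$ there is a homogeneous quasimorphism $\Phi$ on $G$, of defect at most $D_\nu$, such that $|\Phi|\le\nu$ on $H$ and $\Phi(h)=\bar\nu(h)$.
\end{proposition}

\begin{proof}
In this proof, constants depend only on $\nu$. By Lemma~\ref{hemi}(1), commutators in $H$ have $\nu$-norm at most some $c$. On the free abelian group with basis $\{[a]:a\in H\}$, define
\[
p\Bigl(\sum_i n_i[a_i]\Bigr)=\lim_{N\to\infty}\frac1N\,\nu\Bigl(\prod_ia_i^{Nn_i}\Bigr).
\]
Reordering the factors changes the norm by an amount independent of $N$. So the limit exists by subadditivity, and $p$ is well defined and extends to a seminorm over $\mathbb Q$. The Hahn--Banach theorem gives an additive real function $\phi$ with $|\phi|\le p$ and $\phi([h])=p([h])=\bar\nu(h)$.

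We have $p([a^n]-n[a])=0$. Also $(ab)^N$ differs from $a^Nb^N$ by at most $N$ commutators in $H$, so $p([ab]-[a]-[b])\le c$. Thus $a\mapsto\phi([a])$ is a homogeneous quasimorphism on $H$ of defect at most $c$, bounded in absolute value by $\nu$.

The Cayley graph of $G$ for $\Sigma$ is hyperbolic by Lemma~\ref{hemi}(2). Give an edge labelled $s$ the weight $\phi([s])$ if $s\in H$, and $0$ otherwise. Suppose that $s_1\cdots s_r=1$. Deleting the letters outside $H$ leaves an element $a\in H$ with $\nu(a)=O(r)$. So the total weight of the loop is $\phi([a])+O(r)=O(r)$. Lemma~\ref{tiles}, with the edges as tiles, gives a $G$-invariant quasi-cocycle $q$ of defect $O(1)$. Then $g\mapsto q(1,g)$ is a quasimorphism on $G$ that is within $O(1)$ of $\phi$ on $H$. Let $\Phi$ be its homogenisation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{group}]
Suppose that $\bar\nu(f)>0$. We claim that some homogeneous quasimorphism $\Phi$ on $G$ has $\Phi(f)\ne0$ and satisfies $|\Phi|\le\nu$ on $H$. If $f$ satisfies the conditions of Theorem~\ref{main}, take the quasimorphism in (5), which vanishes on $H$. Otherwise take $h_n$ as in Corollary~\ref{upper}. Conjugation invariance gives $|\bar\nu(a)-\bar\nu(b)|\le\nu(ab^{-1})$, so $\bar\nu(h_n)=2n\bar\nu(f)+o(n)$. Let $\Phi_n$ be given by Proposition~\ref{extend} for $h_n$. The defects are uniformly bounded, so
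\[
2n\Phi_n(f)=\Phi_n(h_n)+o(n)=2n\bar\nu(f)+o(n).
\]
Hence $\Phi_n(f)>0$ for large $n$, which proves the claim.

A non-zero value of a homogeneous quasimorphism forces positive stable commutator length \cite{Bav}. Conversely, commutator length is itself a conjugation-invariant norm on $G$. This proves (1).

The claim also proves one direction of (2). For the other, suppose that $\|f^n\|=o(n)$, and let $\Phi$ be a homogeneous quasimorphism with $|\Phi|\le\|\cdot\|$ on $H$. Then $f$ has zero Hofer speed. By Theorem~\ref{main}, it does not satisfy condition (4), so Corollary~\ref{upper} applies. The elements $h_n$ satisfy $\|h_n\|=o(n)$, and therefore $2n\Phi(f)=\Phi(h_n)+o(n)=o(n)$. So $\Phi(f)=0$.
\end{proof}

\end{document}
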